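\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{outline}{Outline}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kb}{\overline{k}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\ee}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\ZZ}{\operatorname{Z}}
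\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title{Witt vector lifts of local Galois representations\\ into reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a finite field of odd characteristic $p$, and let $G$ be a split reductive group for which $p$ is very good. We prove that every continuous homomorphism from the absolute Galois group of a finite extension of $\Q_p$ to $G(k)$ lifts to $G(W(k))$. For general $G$, lifts were previously available only after a possibly ramified extension of the coefficients. The statement fails for $\SL_2$ in characteristic $2$. As a consequence we obtain lifts with unramified coefficients for irreducible representations of number fields. The proof refines the $p$-adic ultrametric by an optimal cocharacter, and then climbs the resulting tower of metric quotients.
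\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a finite field of characteristic $p$, let $W = W(k)$ be its ring of Witt vectors, and let $G$ be a split connected reductive group scheme over $W$. The congruence subgroups of $G(W)$ are the balls of a bi-invariant ultrametric. A map to $G(W)$ that is multiplicative up to an error of $1/p$ induces a homomorphism to $G(k)$, and removing the error means solving a lifting problem.

\begin{definition}
Let $\Gamma$ be a profinite group and $\rb \colon \Gamma \to G(k)$ a continuous homomorphism. A \emph{Witt lift} of $\rb$ is a continuous homomorphism $\rho \colon \Gamma \to G(W)$ whose reduction modulo $p$ is $\rb$.
\end{definition}

This paper is about the following problem, in which $\Gamma_K$ denotes the absolute Galois group of a field $K$.

\begin{question}
\label{q:main}
Let $K$ be a finite extension of $\Q_p$. Does every continuous $\rb \colon \Gamma_K \to G(k)$ have a Witt lift?
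\end{question}

For $G = \GL_n$ there is a long history. B\"ockle found lifts modulo $p^2$ \cite{Boc}. Emerton and Gee found crystalline lifts over the integers of some finite extension of $W[1/p]$ \cite{EG}, and lifts over such rings also come from the work of B\"ockle, Iyengar and Pa\v{s}k\={u}nas \cite{BIP}. Conti, Demarche and Florence lifted unipotent representations to $W/p^r$ when $K$ has enough roots of unity \cite{CDF}. Lifts to $\GL_n(W)$ are the subject of recent work of Luo \cite{Luo}, and we claim no novelty for that case.

For an arbitrary $G$, Pa\v{s}k\={u}nas and Quast proved that the framed deformation ring of $\rb$ is flat, so $\rb$ lifts after extending the coefficients \cite{PQ}. Lin has produced crystalline lifts in many cases, again after such an extension \cite{Lin}. Flatness does not bound the ramification of the extension: the flat algebra $W[[x]]/(x^2 - p)$ has no point over $W/p^2$. To our knowledge, even the existence of lifts to $G(W/p^2)$ was open for general $G$. When the residue characteristic of $K$ is different from $p$ more is known, thanks to the minimally ramified deformations of \cite{CHT, BCT}.

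\medskip

Recall that an odd prime $p$ is \emph{very good} for $G$ if $p \neq 3$ when $G$ has an exceptional factor, $p \neq 5$ when $G$ has a factor of type $E_8$, and $p \nmid n$ when $G$ has a factor of type $A_{n-1}$. Our main result answers Question \ref{q:main} for these primes.

\begin{theorem}[Theorem \ref{thm:padic}]
\label{intro:main}
Let $p$ be odd and very good for $G$, and let $K$ be a finite extension of $\Q_p$. Then every continuous $\rb \colon \Gamma_K \to G(k)$ has a Witt lift.
\end{theorem}

Nothing is assumed about $K$ or $\rb$, and $k$ is not enlarged. The theorem covers all symplectic, special orthogonal and spin groups for every odd $p$, and all exceptional groups for $p \geq 7$. Some restriction on $p$ is needed, in contrast with the theorem of Pa\v{s}k\={u}nas and Quast:

\begin{proposition}[Example \ref{ex:SL2}]
There is a homomorphism $\Gamma_{\Q_2} \to \SL_2(\F_2)$ that does not lift to $\SL_2(W(k)/4)$, for any finite field $k$ of characteristic $2$.
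\end{proposition}

The proof of Theorem \ref{intro:main} applies to other groups with two-dimensional duality. For surface groups, the next statement extends the lifting theorem of \cite{CDF} for unipotent representations to reductive groups. For local fields it overlaps with \cite{BCT}.

\begin{theorem}[Corollary \ref{cor:sylow}]
\label{intro:sylow}
Let $p$ be odd and very good for $G$. Let $\Gamma$ be the absolute Galois group of a finite extension of $\Q_\ell$, or the profinite completion of a closed orientable surface group of positive genus. If the image of $\rb \colon \Gamma \to G(k)$ has a normal Sylow $p$-subgroup, then $\rb$ has a Witt lift.
\end{theorem}

Fakhruddin, Khare and Patrikis lift global representations to a given coefficient ring, assuming that local lifts to that ring exist \cite{FKP}. The two theorems above supply the local lifts over $W$.

\begin{corollary}[Corollary \ref{cor:global}]
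Let $G$ be semisimple, and let $p$ and $[F(\zeta_p) : F]$ be large in terms of the root datum of $G$, where $F$ is a number field. Then every $\rb \colon \Gamma_F \to G(k)$ whose restriction to $\Gamma_{F(\zeta_p)}$ is absolutely irreducible has a Witt lift, possibly infinitely ramified.
\end{corollary}

The strategy comes from Fournier-Facio's work on ultrametric stability \cite[Subsection 2.4 and Section 7]{FF}. There, an approximate homomorphism to an ultrametric group is viewed as a true homomorphism to the quotient by a ball, and is improved by lifting it through a tower of such quotients. The obstruction groups need not vanish: the obstruction dies once a bounded amount of precision is given up. In \cite{FF} what is given up is a bounded number of $p$-adic digits. We cannot afford this, since $\rb$ has only one digit. So we subdivide each digit according to the weights of a rational cocharacter $\lambda$, and give up two units of weight instead.

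To choose $\lambda$, we put a filtration $\Gamma \supset N_1 \supset N_2$ on the source, and take the shortest $\lambda$ for which $\rb(N_i)$ has weight at least $i$. The filtration is built so that there are no obstructions in weights below $2$. Minimality of $\lambda$ removes the obstructions in all other weights. The second step adapts the instability theory of Kempf and Hesselink \cite{Kem, Hes}, and the passage to leading terms due to Kirwan and Ness \cite{Kir, Nes}. The filtration on $\Gamma$ is modelled on Iwasawa's description of the local Iwasawa module \cite[Section 11.2]{NSW}, and is in the spirit of the weighted completions of Hain and Matsumoto \cite{HM}. We were also guided by Bozec's use of canonical flags in quiver varieties \cite{Boz}.

\begin{outline}
Section \ref{s:preli} collects the facts that we quote. In Section \ref{s:weights} we construct the filtration on $\Gamma$, and in Section \ref{s:optimal} the cocharacter $\lambda$. Section \ref{s:lifting} combines them into a general lifting criterion, which is applied in Section \ref{s:applications}. Section \ref{s:q} lists some cases that remain open.
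\end{outline}

\section{Preliminaries}
\label{s:preli}

\begin{notation}
The prime $p$ is odd and very good for $G$, except in Example \ref{ex:SL2} and Section \ref{s:q}. Homomorphisms and cochains are continuous, and a \emph{module} is a finite abelian $p$-group with a continuous action. We put $W_n = W/p^n$, we write $\g$ for the Lie algebra of $G_k$, and we fix a split maximal torus $T$ of $G$.
\end{notation}

\subsection{Duality groups}

Let $\Gamma$ be a profinite group with a character $\ee \colon \Gamma \to \Z_p^\times$. We write $M(1)$ for the twist of $M$ by $\ee$, and $M' = \Hom(M, \Q_p/\Z_p(1))$.

\begin{definition}
The pair $(\Gamma, \ee)$ is a \emph{duality group} if $\cd_p \Gamma \leq 2$, if $\HH^2(\Gamma; \Q_p/\Z_p(1)) \cong \Q_p/\Z_p$, and if for every module $M$ the cup products
\[\HH^i(\Gamma; M) \times \HH^{2-i}(\Gamma; M') \to \Q_p/\Z_p \qquad (i = 0, 1, 2)\]
are perfect pairings of finite groups.
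\end{definition}

By Tate duality, the absolute Galois group of a finite extension of $\Q_\ell$ with the $p$-adic cyclotomic character is a duality group, for every prime $\ell$ \cite[Chapter VII]{NSW}. So is the profinite completion of a closed orientable surface group of positive genus, with $\ee = 1$; see \cite[Section 4]{CDF}.

\subsection{Obstructions}
\label{ss:obs}

\begin{lemma}[{\cite[I.3.4, Proposition 16]{Ser}}]
\label{lem:proj}
Let $\Pi$ and $E$ be profinite groups with $\cd_p \Pi \leq 1$, and let $B$ be a closed normal pro-$p$ subgroup of $E$. Then every homomorphism $\Pi \to E/B$ lifts to $E$.
\end{lemma}

Now let $B \subset A$ be abelian normal $p$-subgroups of a finite group $E$, and let $f \colon \Gamma \to E/B$ be a homomorphism. It makes $A$ and $B$ into $\Gamma$-modules. If $\tilde f \colon \Gamma \to E$ is any continuous map lifting $f$, the cocycle $\tilde f(g) \tilde f(h) \tilde f(gh)^{-1}$ defines a class $o(f) \in \HH^2(\Gamma; B)$, which vanishes exactly when $f$ lifts to a homomorphism. For $z \in \ZZ^1(\Gamma; A/B)$ the product $zf$ is again a homomorphism, and expanding its cocycle gives
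\begin{equation}
\label{eq:obs}
o(zf) = o(f) + \delta(z),
\end{equation}
where $\delta$ is the connecting map of $0 \to B \to A \to A/B \to 0$.

\subsection{Filtrations on reductive groups}
\label{ss:filt}

We work over $\kb$ and fix a faithful representation $V$ of $G$. A \emph{rational cocharacter} $\lambda$ is a cocharacter divided formally by a positive integer. It grades $\End(V)$ and $\g = \bigoplus_{r \in \Q} \g_r$. We write $\g_\lambda^{\geq r}$ and $\g_\lambda^{> r}$ for the corresponding sums, and drop $\lambda$ when it is understood. Let $P_\lambda = L_\lambda \ltimes U_\lambda$ be the associated parabolic subgroup, and $\ell \colon P_\lambda \to L_\lambda$ the projection.

Put $G_\lambda^{\geq 0} = P_\lambda$. For $r > 0$, let $G_\lambda^{\geq r}$ be the product of the root groups $U_\alpha$ with $\langle \alpha, \lambda \rangle \geq r$, taken with respect to a maximal torus containing the image of $\lambda$. By the Chevalley commutator relations, these are normal subgroups of $P_\lambda$ and $[G^{\geq r}, G^{\geq s}] \subset G^{\geq r+s}$. In particular they do not change when $\lambda$ is conjugated by an element of $P_\lambda$. If $\lambda \in X_*(T)_\Q$, they extend to smooth closed subgroup schemes of $G$ over $W$, with the same properties and with Lie algebras $\g^{\geq r}$ over $k$ \cite[Section 5]{Con}.

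Let $r > 0$ and $g \in G^{\geq r}$. Then $g - 1 \in \End(V)$ has all its components in degrees at least $r$. We call its component of degree $r$ the \emph{leading term} $e_r(g)$. If $g = \prod x_\alpha(c_\alpha)$, then $e_r(g) = \sum_{\langle \alpha, \lambda \rangle = r} c_\alpha X_\alpha \in \g_r$. For $v \in \g^{\geq s}$ we have
\begin{equation}
\label{eq:lead}
\Ad(g) v - v \equiv [e_r(g), v] \mod \g^{> r+s}.
\end{equation}

\begin{lemma}
\label{lem:poly}
Let $T'$ be a maximal torus, $g \in G(\kb)$ and $r \geq 0$. The set of $\lambda \in X_*(T')_\Q$ with $g \in G_\lambda^{\geq r}$ is empty, or is defined by inequalities $\langle \chi, \lambda \rangle \geq r$, where $\chi$ ranges over a set of weights of $\End(V)$.
\end{lemma}

\begin{proof}
For $r = 0$, use the weights that occur in $g \in \End(V)$. For $r > 0$, suppose that $g \in G_{\lambda_0}^{\geq r}$, and write $g$ as an ordered product of elements of distinct root groups of $U_{\lambda_0}$. The intersection $G_{\lambda_0}^{\geq r} \cap G_\lambda^{\geq r}$ is the product of the root groups it contains, in any order \cite[14.4]{Bor}. So we may use the roots that occur in $g$.
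\end{proof}

The assumption that $p$ is very good enters only through the next theorem. Its first part is standard, see \cite[I.5]{SS}. The second is \cite[Theorem 1.1]{Her}.

\begin{theorem}
\label{thm:good}
\begin{enumerate}
\item There is a non-degenerate $G$-invariant bilinear form on $\g$.
\item The scheme-theoretic centraliser of any closed subgroup scheme of $G_{\kb}$ is smooth.
\end{enumerate}
\end{theorem}

It follows that the common scheme-theoretic centraliser $C$ of some elements of $G(\kb)$ and some elements of $\g \otimes \kb$ is smooth. Indeed, these elements lie in $H = C_G(C)$ and in $\Lie H$ respectively, so $C = C_G(H)$.

\section{Weights on duality groups}
\label{s:weights}

Throughout this section $(\Gamma, \ee)$ is a duality group.

\begin{definition}
A closed normal subgroup $N_1 \leq \Gamma$ is \emph{admissible} if $\ee(N_1) = 1$ and the quotient $\Pi = \Gamma/N_1$ satisfies $\cd_p \Pi \leq 1$.
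\end{definition}

We fix such an $N_1$, and put $N_0 = \Gamma$. If $M$ is a $\Pi$-module, then so is $M'$. We view $\HH^1(\Pi; M)$ as a subgroup of $\HH^1(\Gamma; M)$. A class in the latter restricts to a well-defined homomorphism $N_1 \to M$.

\subsection{The second step of the filtration}

\begin{proposition}
\label{prop:N2}
There is a closed normal subgroup $N_2$ of $\Gamma$, contained in $N_1$, such that $Y = N_1/N_2$ is an abelian pro-$p$ group and the following hold.
\begin{enumerate}
\item The functor $\Hom_\Pi(Y, -)$ is exact on $\Pi$-modules.
\item For every $\Pi$-module $M$, the classes in $\HH^1(\Gamma; M)$ that vanish on $N_2$ form the annihilator of $\HH^1(\Pi; M')$. Hence $\HH^1(\Pi; M')$ is in turn their annihilator.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be the largest abelian pro-$p$ quotient of $N_1$. Since $\HH^2(\Pi; M) = 0$, restriction identifies $\HH^1(\Gamma; M)/\HH^1(\Pi; M)$ with $\Hom_\Pi(X, M)$. The cup product of two classes inflated from $\Pi$ is zero, so we can define an additive functor
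\[\cH(M) = \HH^1(\Pi; M')^\perp / \HH^1(\Pi; M) \ \subset \ \Hom_\Pi(X, M).\]
If $a \colon M \to M_1$ is injective, then $\HH^1(\Pi; M_1') \to \HH^1(\Pi; M')$ is surjective, because $\cd_p \Pi \leq 1$. Therefore, for $f \in \Hom_\Pi(X, M)$,
\begin{equation}
\label{eq:left}
a \circ f \in \cH(M_1) \ \Longleftrightarrow \ f \in \cH(M).
\end{equation}
In particular $\cH$ is left exact. Let $\chi_\Gamma$ and $\chi_\Pi$ denote the Euler characteristics $\prod_i |\HH^i|^{(-1)^i}$. Duality gives $|\HH^2(\Gamma; M)| = |\HH^0(\Pi; M')|$, so
\[|\cH(M)| = \frac{|\HH^1(\Gamma; M)|}{|\HH^1(\Pi; M)| \cdot |\HH^1(\Pi; M')|} = \frac{\chi_\Pi(M) \, \chi_\Pi(M')}{\chi_\Gamma(M)}.\]
This is multiplicative in short exact sequences. Thus $\cH$ is exact.

Let $X_0 \subset X$ be the intersection of the kernels of all $f \in \cH(M)$, over all $M$, and let $N_2$ be its preimage in $N_1$. Both assertions follow once we know that $\cH(M) = \Hom_\Pi(X/X_0, M)$. One inclusion is clear. For the other, suppose that $h \in \Hom_\Pi(X, M)$ kills $X_0$. By compactness, $h$ kills the kernel of some $f = (f_1, \ldots, f_s)$ with $f_j \in \cH(M_j)$. Let $M_0$ be the image of $f$. Then $f \in \cH(M_0)$ by \eqref{eq:left}, and $h$ is the composite of $f$ with a map $M_0 \to M$. So $h \in \cH(M)$.
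\end{proof}

\subsection{Lifting in weights below two}

\begin{lemma}
\label{lem:window}
Let $A$ and $B$ be normal $p$-subgroups of a finite group $E$, with $A$ abelian. Let $f \colon \Gamma \to E/B$ be a homomorphism with $f(N_1) \subset AB/B$ and $f(N_2) = 1$. Then $f$ lifts to a homomorphism $\tilde f \colon \Gamma \to E$ with $\tilde f(N_1) \subset A$ and $\tilde f(N_2) = 1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:proj} we can write $\Gamma/N_2 = Y \rtimes \Pi$, and lift $f|_\Pi$ to $E$. This lift makes $A \to AB/B$ into a surjection of $\Pi$-modules. By Proposition \ref{prop:N2}, the map $f|_Y \in \Hom_\Pi(Y, AB/B)$ lifts to $\Hom_\Pi(Y, A)$. The two lifts together define $\tilde f$.
\end{proof}

We also need a linear version.

\begin{definition}
A \emph{filtered module} is a $\Gamma$-module $M$ killed by $p$, with a decreasing, exhaustive, separated and left-continuous filtration by submodules $(M^{\geq s})_{s \in \Q}$ having rational jumps, such that
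\[(g - 1) M^{\geq s} \subset M^{\geq s+i} \quad \text{for } g \in N_i, \ i = 1, 2.\]
The jumps are the \emph{degrees} of $M$. A cocycle $z \in \ZZ^1(\Gamma; M)$ has \emph{degree at least $s$} if $z(N_i) \subset M^{\geq s+i}$ for $i = 0, 1, 2$.
\end{definition}

Quotients of filtered modules are filtered. So is $M'$, where $(M')^{\geq s}$ is the annihilator of $M^{> -s}$.

\begin{lemma}
\label{lem:linear}
Let $M$ be a filtered module with degrees in $[s, s+2)$.
\begin{enumerate}
\item A cocycle of degree at least $s$ in a quotient $M/B$ lifts to a cocycle of degree at least $s$ in $M$.
\item Let $z$ be a cocycle of degree at least $s$ in $M$, and let $c$ be a cocycle of degree at least $-s-2+\eta$ in $M'$, where $\eta > 0$. Then $z$ and $c$ are orthogonal.
\end{enumerate}
\end{lemma}

\begin{proof}
$1.$ Use bars for images in $\Aut(M)$. The group $\overline{N}_2$ is trivial, and $(g-1)(h-1) = 0$ for $g, h \in \overline{N}_1$. Moreover $\overline{N}_1$ acts trivially on $M^{\geq s+1}$ and on $M/M^{\geq s+1}$. Therefore $A = M^{\geq s+1} \times \overline{N}_1$ is an abelian normal $p$-subgroup of $E = M \rtimes \overline{\Gamma}$. If $z$ is the given cocycle, apply Lemma \ref{lem:window} to $g \mapsto (z(g), \overline{g}) \in E/B$.

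\medskip

$2.$ Let $\widetilde{M} = M \oplus \F_p \, a$, where $g a = a + z(g)$ and $a$ has degree $s$. This is a filtered module with degrees in $[s, s+2)$. Its dual is an extension
\[0 \to \F_p(1) \to \widetilde{M}' \to M' \to 0,\]
whose connecting map is, up to sign, the cup product with $z$. The degrees of $\widetilde{M}'$ lie in $(-s-2, -s]$. After decreasing $\eta$, they lie in $[-s-2+\eta, -s+\eta)$. By Item $1$, the cocycle $c$ lifts to $\widetilde{M}'$, so its image under the connecting map is zero.
\end{proof}

\section{Optimal filtrations}
\label{s:optimal}

In this section we fix subgroups $S_0 \supset S_1 \supset S_2$ of $G(k)$, where $S_1$ is a normal $p$-subgroup of $S_0$. We also fix a positive definite Weyl-invariant rational quadratic form on $X_*(T)_\Q$. It gives a conjugation-invariant norm $|\cdot|$ on the rational cocharacters of $G_{\kb}$.

\begin{definition}
A rational cocharacter $\lambda$ of $G_{\kb}$ is \emph{adapted} if $S_i \subset G_\lambda^{\geq i}$ for $i = 0, 1, 2$. It is \emph{optimal} if it has the smallest norm among the adapted ones.
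\end{definition}

\begin{lemma}
\label{lem:exists}
After conjugating the $S_i$ by an element of $G(k)$, there is an optimal $\lambda \in X_*(T)_\Q$.
\end{lemma}

\begin{proof}
By the Borel--Tits theorem \cite[Proposition 3.1]{BT}, some parabolic subgroup contains the normaliser of $S_1$, and has $S_1$ in its unipotent radical. A large multiple of a cocharacter defining it is adapted.

By Lemma \ref{lem:poly}, the adapted elements of $X_*(T')_\Q$ form a rational polyhedron, for each maximal torus $T'$. After conjugating $T'$ to $T$, only finitely many polyhedra arise. On a non-empty one, the norm attains its minimum at a rational point. So an optimal $\lambda$ exists.

Let $\mu$ also be optimal. The group $P_\lambda \cap P_\mu$ contains a maximal torus $T'$. Conjugating $\lambda$ by $P_\lambda$ and $\mu$ by $P_\mu$, we may assume that both lie in $X_*(T')_\Q$. Their midpoint is adapted, so they are equal by strict convexity of the norm. Thus $P_\lambda$ does not depend on $\lambda$. The Galois group of $\kb/k$ fixes the $S_i$ and preserves the norm, so $P_\lambda$ is defined over $k$. Hence a $G(k)$-conjugate of $P_\lambda$ contains $T$. Conjugating $\lambda$ within this parabolic subgroup, we can move it into $X_*(T)_\Q$.
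\end{proof}

The next proposition is the reason for minimising the norm.

\begin{proposition}
\label{prop:kempf}
Let $\lambda$ be optimal, let $r > 0$, and let $\f \in \g_{-r}$. Suppose that $\Ad(\ell(g))\f$ is a multiple of $\f$ for all $g \in S_0$, and that $[e_i(g), \f] = 0$ for all $g \in S_i$, $i = 1, 2$. Then $\f = 0$.
\end{proposition}

\begin{proof}
Choose $n \geq 1$ such that $n\lambda$ is a cocharacter. It scales $\f$ by a non-trivial character. So for each $g \in S_0$ there is $t_g \in \kb^\times$ such that $\ell'(g) = \ell(g) \cdot (n\lambda)(t_g)$ fixes $\f$. Let $C$ be the common centraliser of all the $\ell'(g)$ and all the $e_i(g)$. Then $\f \in \Lie C$, and $C$ is smooth by Theorem \ref{thm:good}. It therefore suffices to prove that $C(\kb) \subset P_\lambda$, since then $\f \in \g^{\geq 0} \cap \g_{-r} = 0$.

Let $c \in C(\kb)$, and let $\mu$ be the conjugate of $\lambda$ by $c$. Then $\ell'(g) \in P_\mu$ and $e_i(g) \in \g_\mu^{\geq i}$. Choose a maximal torus $T'$ of $P_\lambda \cap P_\mu$, and replace $\mu$ by a $P_\mu$-conjugate in $X_*(T')_\Q$. Choose $u \in U_\lambda$ such that $T'' = uT'u^{-1}$ lies in $L_\lambda$, and let $\nu$ be the conjugate of $\mu$ by $u$. Now $\lambda$ and $\nu$ lie in $X_*(T'')_\Q$, they have the same norm, and
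\[u \, \ell'(g) \, u^{-1} \in P_\nu, \qquad \Ad(u) \, e_i(g) \in \g_\nu^{\geq i}.\]
Both $P_\nu$ and $\g_\nu^{\geq i}$ are stable under $T''$. Conjugate the first element by $(n\lambda)(t)$ and let $t \to 0$. This gives $\ell'(g) \in P_\nu$, and so $\ell(g) \in P_\nu$. Take the component of $\lambda$-degree $i$ of the second element. This gives $e_i(g) \in \g_\nu^{\geq i}$.

We claim that $\lambda_\eta = (1-\eta)\lambda + \eta\nu$ is adapted for all small rational $\eta > 0$. An element $g \in S_0$ is the product of $\ell(g)$ and an element of $U_\lambda$. The first factor lies in $P_\lambda \cap P_\nu \subset P_{\lambda_\eta}$ by Lemma \ref{lem:poly}, and $U_\lambda \subset P_{\lambda_\eta}$ for small $\eta$. Next, write $g \in S_i$ as a product of root elements for $T''$, with distinct roots of $\lambda$-degree at least $i$. The roots of $\lambda$-degree exactly $i$ that occur in $g$ also occur in $e_i(g)$, so they have $\nu$-degree at least $i$. The other roots have $\lambda$-degree larger than $i$. For small $\eta$, all of them have $\lambda_\eta$-degree at least $i$. This proves the claim.

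Optimality gives $|\lambda_\eta| \geq |\lambda| = |\nu|$, which forces $\nu = \lambda$. As $u \in P_\lambda$, we get $P_\mu = P_\lambda$. So $c$ normalises $P_\lambda$, and hence belongs to it.
\end{proof}

\section{Lifting along metric quotients}
\label{s:lifting}

Our goal is the following criterion.

\begin{theorem}
\label{thm:criterion}
Let $(\Gamma, \ee)$ be a duality group, and let $\rb \colon \Gamma \to G(k)$ be a homomorphism. Suppose that $\rb(N_1)$ is a $p$-group, for some admissible subgroup $N_1$. Then $\rb$ has a Witt lift.
\end{theorem}

\begin{notation}
Let $N_2$ be given by Proposition \ref{prop:N2}, and put $S_i = \rb(N_i)$. Since $G(W) \to G(k)$ is surjective, we are free to conjugate $\rb$. So by Lemma \ref{lem:exists} we can fix an optimal $\lambda \in X_*(T)_\Q$, and we put $P = P_\lambda$. We write $\ell(g)$ and $e_i(g)$ for $\ell(\rb(g))$ and $e_i(\rb(g))$. By \eqref{eq:lead}, the action $\Ad \circ \rb$ makes $\g$ into a filtered module. We identify $\g_r$ with the $\Pi$-module $\g^{\geq r}/\g^{> r}$.
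\end{notation}

\subsection{Giving up two units of weight}

For $r \in \Q$ let $A_r = \g^{\geq r-2}/\g^{\geq r}$, and let $Z_r$ be the group of cocycles of degree at least $r - 2$ in $A_r$. Explicitly, these are the cocycles that send $N_1$ into $\g^{\geq r-1}/\g^{\geq r}$ and vanish on $N_2$. The sequence
\[0 \to \g_r \to \g^{\geq r-2}/\g^{> r} \to A_r \to 0\]
gives a connecting map $\delta_r \colon Z_r \to \HH^2(\Gamma; \g_r)$.

\begin{proposition}
\label{prop:onto}
The map $\delta_r$ is surjective for every $r \geq 2$.
\end{proposition}

\begin{proof}
Composing the form of Theorem \ref{thm:good} with the trace of $k/\F_p$, we identify
\[(\g_r)' = \g_{-r}(1), \qquad A_r' = (\g^{> -r}/\g^{> 2-r})(1).\]
Let $\f \in \HH^0(\Gamma; \g_{-r}(1))$ be orthogonal to the image of $\delta_r$. By duality, it is enough to show that $\f = 0$. We check the hypotheses of Proposition \ref{prop:kempf}. The first one holds because $\Ad(\ell(g))\f = \ee(g)^{-1}\f$.

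View $\f$ as an element of $\g_{-r} \subset \g$, and consider the cocycle
\[c(g) = \ee(g) \Ad(\rb(g))\f - \f \ \in \ A_r'.\]
It represents the image of $\f$ under the connecting map of the dual sequence. Connecting maps are adjoint up to sign, so $c$ is orthogonal to $Z_r$. By \eqref{eq:lead},
\begin{equation}
\label{eq:c}
c(g) \equiv [e_i(g), \f] \mod \g^{> i-r} \qquad \text{for } g \in N_i, \ i = 1, 2.
\end{equation}

We begin with $i = 1$. The submodule $M = \g^{\geq r-1}/\g^{\geq r}$ of $A_r$ is a $\Pi$-module, and every cocycle in $M$ that vanishes on $N_2$ belongs to $Z_r$. So the image of $c$ in $M' = (\g^{> -r}/\g^{> 1-r})(1)$ is orthogonal to all such cocycles. By Proposition \ref{prop:N2}, this image vanishes on $N_1$. In view of \eqref{eq:c}, we have $[e_1(g), \f] = 0$ for all $g \in N_1$.

We turn to $i = 2$. Let $D = \g_{2-r}(1)$, which is a submodule of $A_r'$ and is dual to the quotient $\g_{r-2}$ of $A_r$. Choose $\eta > 0$ so small that $\g^{> j-r} = \g^{\geq j-r+\eta}$ for $j = 0, 1, 2$. Then the degrees of $A_r'$ lie in $[-r+\eta, 2-r+\eta)$. We have just seen that $c(N_1)$ lies in $\g^{> 1-r}/\g^{> 2-r}$, and $c(N_2) \subset D$ by \eqref{eq:c}. So the image of $c$ in $A_r'/D$ has degree at least $-r+\eta$.

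By Item $1$ of Lemma \ref{lem:linear}, this image lifts to a cocycle $c_1$ in $A_r'$ of degree at least $-r+\eta$. In particular $c_1(N_2) = 0$. By Item $2$ of the same lemma, $c_1$ is orthogonal to $Z_r$. Therefore $c_2 = c - c_1$ is a cocycle in $D$ that is orthogonal to $Z_r$, and agrees with $c$ on $N_2$.

Using Item $1$ once more, every element of $\ZZ^1(\Pi; \g_{r-2})$ is the image of an element of $Z_r$. Thus the class of $c_2$ in $\HH^1(\Gamma; D)$ is orthogonal to $\HH^1(\Pi; \g_{r-2})$. By Proposition \ref{prop:N2}, it vanishes on $N_2$. So $c$ vanishes on $N_2$, and \eqref{eq:c} gives $[e_2(g), \f] = 0$ for all $g \in N_2$. Now $\f = 0$ by Proposition \ref{prop:kempf}.
\end{proof}

\subsection{Climbing the tower}

Call a homomorphism $\rho \colon \Gamma \to P(W_n)$ \emph{adapted} if $\rho(N_i) \subset G^{\geq i}(W_n)$ for $i = 1, 2$. By the choice of $\lambda$, the homomorphism $\rb$ is adapted. So Theorem \ref{thm:criterion} follows from the next proposition, by induction on $n$ and passage to the limit.

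\begin{proposition}
\label{prop:step}
Let $\rho \colon \Gamma \to P(W_n)$ be an adapted lift of $\rb$. Then $\rho$ lifts to an adapted homomorphism $\Gamma \to P(W_{n+1})$.
\end{proposition}

\begin{proof}
Put $R = W_{n+1}$. For $r \geq 0$, let $J^{\geq r}$ be the kernel of the surjection $G^{\geq r}(R) \to G^{\geq r}(W_n)$. It is normal in $P(R)$ and isomorphic to $\g^{\geq r}$, with $P(R)$ acting through the adjoint action of $P(k)$. Let $J^{> r}$ correspond to $\g^{> r}$. The groups
\[E_r = P(R)/J^{\geq r}\]
interpolate between $E_0 = P(W_n)$ and $P(R)$. As $n$ and $r$ vary, they are the quotients by the balls of an ultrametric on $P(W)$ that refines the $p$-adic one. For $r \geq 2$, we call a homomorphism $\Gamma \to E_r$ adapted if it sends $N_i$ into $G^{\geq i}(R)/J^{\geq r}$ for $i = 1, 2$.

We first lift $\rho$ to $E_2$. Let $E = P(R)/G^{\geq 2}(R)$. Its normal subgroup $A = G^{\geq 1}(R)/G^{\geq 2}(R)$ is an abelian $p$-group. Let $B$ be the image of $J^{\geq 0}$ in $E$, so that $E/B = P(W_n)/G^{\geq 2}(W_n)$. Since $\rho$ is adapted, Lemma \ref{lem:window} applies to the induced map $\Gamma \to E/B$. It gives a lift $\tilde f \colon \Gamma \to E$ with $\tilde f(N_1) \subset A$ and $\tilde f(N_2) = 1$. Now $J^{\geq 0} \cap G^{\geq 2}(R) = J^{\geq 2}$, so $E_2$ is the fibre product of $P(W_n)$ and $E$ over $E/B$. The pair $(\rho, \tilde f)$ is thus an adapted lift of $\rho$ to $E_2$.

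Next, let $r \geq 2$, and suppose that $f \colon \Gamma \to E_r$ is an adapted lift of $\rho$. We use Subsection \ref{ss:obs} for the group $P(R)/J^{> r}$ and its abelian normal subgroups
\[J^{\geq r}/J^{> r} \ \subset \ J^{\geq r-2}/J^{> r}.\]
The obstruction $o(f)$ lies in $\HH^2(\Gamma; \g_r)$. By Proposition \ref{prop:onto}, there is $z \in Z_r$ with $\delta_r(z) = -o(f)$. The homomorphism $zf$ still lifts $\rho$, because $r - 2 \geq 0$. It is still adapted, because $z(N_2) = 0$ and $z(N_1)$ lies in the image of $J^{\geq r-1} \subset G^{\geq 1}(R)$. By \eqref{eq:obs}, it lifts to $P(R)/J^{> r}$. Any such lift is adapted, since $J^{\geq r} \subset G^{\geq 2}(R)$.

We apply this step to the degrees $r \geq 2$ of $\g$ in increasing order. There are finitely many of them, and after the last one we reach $P(R)$.
\end{proof}

\begin{remark}
The argument works unchanged for any surjection of finite local $W$-algebras with residue field $k$ whose kernel has length one. So the adapted lifts of $\rb$ form a formally smooth subfunctor of its framed deformation functor.
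\end{remark}

\section{Lifting Galois representations}
\label{s:applications}

\subsection{Fields of residue characteristic $p$}

Let $K$ be an extension of $\Q_p$ of degree $d$, and let $\ee$ be the cyclotomic character. We need an admissible subgroup contained in wild inertia. Write $\ee = \omega \cdot \ee_1$, where $\omega$ has order dividing $p - 1$ and $\ee_1$ takes values in $1 + p\Z_p$.

\begin{lemma}
\label{lem:free}
There is a free pro-$p$ quotient $\Phi$ of $\Gamma_K$ through which both $\ee_1$ and the unramified quotient $\Gamma_K \to \Z_p$ factor.
\end{lemma}

\begin{proof}
Let $\Delta$ be the largest pro-$p$ quotient of $\Gamma_K$. If $\mu_p \not\subset K$, then $\Delta$ is free \cite[Theorem 7.5.11]{NSW}, and we take $\Phi = \Delta$.

Suppose that $\mu_p \subset K$. Then $\ee = \ee_1$, the degree $d$ is even, and $\Delta$ has rank $d + 2$. We use the Jannsen--Wingberg presentation of $\Gamma_K$, valid for odd $p$; see \cite{JW} or \cite[Theorem 7.5.14]{NSW}. The generator of tame inertia dies in $\Delta$. What remains is a pro-$p$ presentation of $\Delta$ with generators $\sigma, x_0, \ldots, x_d$ and a single relation
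\[x_0^\sigma = x_0^a \, x_1^b \, [x_1, x_2] [x_3, x_4] \cdots [x_{d-1}, x_d],\]
where $a, b \in \Z_p$ and the $x_j$ come from wild inertia. Let $\Phi$ be obtained by killing $x_0$ and all $x_j$ with $j$ odd. The relation becomes trivial, so $\Phi$ is free on $\sigma, x_2, x_4, \ldots, x_d$. The unramified quotient factors through $\Phi$.

It remains to see that $\ee$ is trivial on the generators that we killed. Every cocycle $\Gamma_K \to \Z_p(1)$ factors through $\Delta$. By Kummer theory, every homomorphism $\Delta \to \mu_p$ is the reduction of such a cocycle. So, by Nakayama's Lemma, there are cocycles with arbitrary values on the $d + 2$ generators. Let $j$ be odd, and take the cocycle with value $1$ at $x_{j+1}$ and $0$ at the other generators. The letter $x_{j+1}$ occurs in the relation only through $[x_j, x_{j+1}]$. On this commutator the cocycle is a unit multiple of $\ee(x_j) - 1$. Hence $\ee(x_j) = 1$. The same argument with $\sigma$ in place of $x_{j+1}$ gives $\ee(x_0) = 1$.
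\end{proof}

We can now deduce Theorem \ref{intro:main}.

\begin{theorem}
\label{thm:padic}
Every homomorphism $\rb \colon \Gamma_K \to G(k)$ has a Witt lift.
\end{theorem}

\begin{proof}
Let $\Gamma^t$ be the tame quotient of $\Gamma_K$. Let $\Pi$ and $N_1$ be the image and the kernel of $\Gamma_K \to \Gamma^t \times \Phi$. Since $\omega$ is tame, $\ee$ factors through $\Pi$. The kernel of $\Pi \to \Phi$ embeds in the kernel of the unramified quotient $\Gamma^t \to \Z_p$, which has order prime to $p$. So a Sylow $p$-subgroup of $\Pi$ is isomorphic to $\Phi$, and $\cd_p \Pi \leq 1$. Thus $N_1$ is admissible. It lies in wild inertia, so $\rb(N_1)$ is a $p$-group, and Theorem \ref{thm:criterion} applies.
\end{proof}

\subsection{Corollaries}

The next statement includes Theorem \ref{intro:sylow}.

\begin{corollary}
\label{cor:sylow}
Let $(\Gamma, \ee)$ be a duality group. If the image of $\rb \colon \Gamma \to G(k)$ has a normal Sylow $p$-subgroup $S$, then $\rb$ has a Witt lift.
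\end{corollary}

\begin{proof}
Let $N_1 = \rb^{-1}(S) \cap \ker \ee$. The quotient $\Gamma/N_1$ embeds in $(\rb(\Gamma)/S) \times \Z_p^\times$. As $p$ is odd, its Sylow $p$-subgroup is trivial or isomorphic to $\Z_p$. So $N_1$ is admissible, and we apply Theorem \ref{thm:criterion}.
\end{proof}

\begin{corollary}
\label{cor:ell}
Suppose that $G_k$ has a faithful representation of dimension $n < p - 1$, and let $K$ be a finite extension of $\Q_\ell$, for any prime $\ell$. Then every $\rb \colon \Gamma_K \to G(k)$ has a Witt lift.
\end{corollary}

\begin{proof}
The group $H = \rb(\Gamma_K) \subset \GL_n(k)$ is solvable. Let $\overline{H}$ be its image in the semisimplification of $k^n$. The kernel of $H \to \overline{H}$ is a $p$-group, and $\overline{H}$ has no non-trivial normal $p$-subgroup. By \cite[Theorem B]{HH}, an element of order $p$ in such a linear group has minimal polynomial of degree at least $p - 1$. So $\overline{H}$ has order prime to $p$, and Corollary \ref{cor:sylow} applies.
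\end{proof}

\begin{corollary}
\label{cor:global}
For each semisimple root datum there are constants $p_0$ and $a_0$ with the following property. Let $G$ have this root datum, let $p \geq p_0$, and let $F$ be a number field with $[F(\zeta_p) : F] > a_0$. If the restriction of $\rb \colon \Gamma_F \to G(k)$ to $\Gamma_{F(\zeta_p)}$ is absolutely irreducible, then $\rb$ has a Witt lift, possibly infinitely ramified.
\end{corollary}

\begin{proof}
Let $\Sigma$ be the set of finite places that divide $p$ or at which $\rb$ ramifies. Let $\mathcal{O}$ be the ring of integers of a $p$-adic field with residue field $k$. By \cite[Theorem B and the remark after it]{FKP}, there are constants $p_0$ and $a_0$ such that, under our hypotheses, $\rb$ lifts to $G(\mathcal{O})$ as soon as each $\rb|_{\Gamma_{F_v}}$ with $v \in \Sigma$ does. Enlarging $p_0$, we can obtain the local lifts for $\mathcal{O} = W$ from Corollary \ref{cor:ell}.
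\end{proof}

\subsection{A representation without Witt lifts}

\begin{example}
\label{ex:SL2}
Let $p = 2$, and let $e \colon \Gamma_{\Q_2} \to \{0, 1\} = \F_2$ be the quadratic character of $\Q_2(\sqrt{-1})$. Put
\[w = \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}, \qquad \rb(g) = w^{e(g)} \bmod 2.\]
This is a homomorphism to $\SL_2(\F_2) \subset \SL_2(k)$. In $\SL_2(W/4)$ we have $w^2 = I + 2I$. So the obstruction to lifting $\rb$ to $\SL_2(W/4)$ is represented by the cocycle $(g, h) \mapsto e(g)e(h) I \in \mathfrak{sl}_2(k)$.

In characteristic $2$, the two diagonal entries of an element of $\mathfrak{sl}_2(k)$ agree. Hence the upper left entry is a $w$-invariant linear form on $\mathfrak{sl}_2(k)$. It sends the obstruction to $e \cup e \in \HH^2(\Gamma_{\Q_2}; \F_2) \otimes k$. This class is the Hilbert symbol $(-1, -1)$ of $\Q_2$, which is non-trivial. So $\rb$ does not lift to $\SL_2(W/4)$.
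\end{example}

\section{Further remarks and open questions}
\label{s:q}

It is important that we start from $G(k)$, since homomorphisms to $G(W_n)$ need not lift when $n \geq 2$. For instance, let $p$ be odd and $K = \Q_p(\zeta_p)$. Local class field theory gives a character $\Gamma_K \to (\Z/p^2)^\times$ that is non-trivial on $\zeta_p \in K^\times$. It cannot lift to $\Z_p^\times$, which has no element of order $p$. Proposition \ref{prop:step} singles out a class of homomorphisms for which this does not happen.

Both parts of Theorem \ref{thm:good} hold for $\GL_n$ in every characteristic, so our proof also covers $\GL_n$ for all odd $p$. In general we do not settle the primes that are not very good, and our only counterexample has $p = 2$.

\begin{question}
Does Theorem \ref{intro:main} hold for every odd prime?
\end{question}

The lifts that we construct factor through a parabolic subgroup, and their Levi part factors through $\Pi$. We have no control on their $p$-adic Hodge theory.

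\begin{question}
In Theorem \ref{intro:main}, can the Witt lift be chosen to be de Rham?
\end{question}

Finally, for surface groups the hypothesis on the image in Theorem \ref{intro:sylow} is used only to find an admissible subgroup.

\begin{question}
Let $p$ be odd and very good for $G$. Does every homomorphism from a closed orientable surface group to $G(k)$ lift to $G(W)$?
\end{question}

\end{document}
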